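# The moduli spaces of tetragonal and pentagonal curves are rational

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

We work over $\mathbb C$. Let $\mathcal M^1_{g,d}\subset\mathcal M_g$ be the closure of the locus of $d$-gonal curves. It is a proper subvariety exactly when $g\ge 2d-1$. For $d\le5$ it is classically known to be unirational (see [AC]). The following rationality results were known.

* For $d=2$ it is rational (Katsylo and Bogomolov; see [BK]).
* For $d=3$ it is rational (Shepherd-Barron [SB], Ma [Ma1, Ma2]).
* For $d=4$ it is rational if $g=7$ (Böhning–von Bothmer–Casnati [BBC]), or if $g\equiv1,2,5,6,9,10 \pmod{12}$ and $g\neq9,45$ (Ma [Ma3]).

Ma [Ma2] asked whether the tetragonal and pentagonal loci are rational. We answer this in every genus.

**Theorem.** *The locus $\mathcal M^1_{g,4}$ is rational for every $g\ge7$. The locus $\mathcal M^1_{g,5}$ is rational for every $g\ge9$.*

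The new tetragonal cases are $g\equiv0,3,4,7,8,11\pmod{12}$ with $g>7$, and $g=9,45$. To my knowledge the pentagonal statement was not known for any $g\ge9$. Its first case is the Brill–Noether divisor in $\mathcal M_9$.

The plan resembles that of Takagi and Zucconi's work on hyperelliptic spin curves [TZ]. They encode a curve by a rational curve in a quasi-homogeneous variety, reduce to a disconnected triangular group, and divide by that group one step at a time. We encode a cover of $\mathbb P^1$ by a section of a bundle with prehomogeneous fibres. Here the passage to a triangular subgroup adds at most 23 free parameters, whatever the genus. We then show that the moduli space already contains that many free parameters.

This last step is a form of the no-name method [BK, SB, Ma3]. Our version, Proposition 2.3, allows nontrivial stabilizers, and so avoids the linearization obstruction met in [Ma3].

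**Conventions.** Put $V_k=H^0(\mathbb P^1,\mathcal O(k))$, and let $\Theta$ be the tangent bundle of $\mathbb P^1$. The symbol $X/G$ denotes a model of $\mathbb C(X)^G$. Equivariant bundles and maps need only be defined on dense invariant open sets. "Generically free" means that the general stabilizer is trivial.

## 2. A rationality criterion

Call a group *triangular* if it is an extension of a diagonalizable group by a unipotent group.

Let $G$ be the automorphism group of $\mathbb P^1$ together with finitely many vector bundles, where automorphisms may move $\mathbb P^1$. We also allow $G$ to be the kernel of a character of this group that is nontrivial on the torus of scalar automorphisms. The graded pieces $\mathcal O(k)^a$ of the Harder–Narasimhan filtrations of the bundles will be called *blocks*. Summing over all blocks, put

$$\ell(G)=\begin{cases}1+\sum\binom a2&\text{if some block has $k$ and $a$ both odd,}\\[2pt] 3+\sum_{k\text{ even}}\binom a2+\sum_{k\text{ odd}}\binom{a+1}2&\text{otherwise.}\end{cases}$$

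**Lemma 2.1.** *There is a triangular subgroup $S\subset G$ with $\dim G/S=\ell(G)$ such that the twist of $G/S$ by any $G$-torsor over any field $K\supset\mathbb C$ is $K$-rational.*

*Proof.* The subgroup constructed below contains the scalars, so passing to the kernel of a character does not change $G/S$. We may therefore take the full automorphism group. A torsor gives a conic over $K$ carrying $K$-forms of the blocks.

In the first case some block has odd degree, so the conic is $\mathbb P^1_K$. Let $S$ be a Borel subgroup. The twist of $G/S$ is a product of $\mathbb P^1_K$ and split flag varieties.

In the second case, let $J\cong\mathcal O(1)^2$ be the cokernel of $\Theta^{-1}\to H^0(\Theta)^*\otimes\mathcal O$. For odd $k$ put $J_k=J\otimes\Theta^{(k-1)/2}$. These bundles are canonically defined on every conic. Consider the variety of the following data:

1. an ordered orthogonal decomposition of $H^0(\Theta)$ into three lines, that is, a polar triangle of the conic;
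2. for each block $\mathcal G$ with $k$ even, a complete flag in $\operatorname{Hom}(\Theta^{k/2},\mathcal G)$;
3. for each block with $k$ odd, a filtration with quotients isomorphic to $J_k$, and for each quotient such an isomorphism up to a scalar.

The group $G$ acts transitively on these data. The stabilizer $S$ is an extension of $(\mathbb Z/2)^2\times(\text{torus})$ by a unipotent group.

After twisting, factor (1) is birational to the flag variety of $K^3$ by Gram–Schmidt, and the factors (2) are split flag varieties. In (3), write $a=2j$. The twisted block is $J_k^{\oplus j}$ by the Noether–Deuring theorem. Let $D=\operatorname{End}(J)$, a quaternion algebra over $K$. The factor (3) is the quotient of $GL_j(D)$ by the upper triangular matrices with scalar diagonal entries. It is birational to $D^{\binom j2}\times\mathbb P(D)^j$, which has dimension $\binom{a+1}2$. ∎

An *affine bundle* is a torsor under a vector bundle. A *tower* is a $G$-variety obtained from a Grassmannian of a $G$-module (possibly a point) by repeatedly passing to an equivariant affine bundle or an equivariantly birational variety. Dividing an affine bundle $X\to Y$ by an equivariant subbundle of its translations gives two affine bundles $X\to X'\to Y$.

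**Lemma 2.2.** *The quotient of a tower by a triangular group $S$ is rational.*

*Proof.* We use Miyata's lemma [Mi]: if a group acts on $L[x]$ preserving the field $L$, then the invariant field of $L(x)$ is purely transcendental over that of $L$.

Let $X\to Y$ be an equivariant affine bundle with $Y$ affine. The fibrewise affine functions on $X$ form a locally finite $S$-module. Choose a finite-dimensional submodule generating $\mathbb C(X)$ over $\mathbb C(Y)$, and adjoin a triangular basis of it one element at a time. Each element lies in the preceding field or is transcendental over it. By Miyata's lemma, $X/S$ is rational over $Y/S$.

Every nonempty invariant open subset of an affine $S$-variety contains an invariant affine one, since the ideal of its complement contains an eigenvector. Finally, the big Schubert cell for an $S$-stable flag is an affine space on which $S$ acts affinely. The lemma follows by induction. ∎

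**Proposition 2.3.** *Let $Y$ be a tower, $X\to Y$ an equivariant affine bundle, and $R$ an equivariant vector bundle on $Y$, possibly zero. Let $H$ be the stabilizer of a general $y\in Y$, and $H_u$ its unipotent radical. Suppose that:*

* (a) *$H_u$ acts trivially on $R_y$, and $H/H_u$ acts generically freely on $R_y$;*
* (b) *there is an $H$-equivariant affine surjection $X_y\to R_y$;*
* (c) *$\varepsilon:=\dim X_y-\dim H_u-\dim R_y\ge\ell(G)$.*

*Then $X/G$ is rational.*

*Proof.* Put $K=\mathbb C(Y)^G$. After shrinking $Y$, the generic fibre $Y_K$ of $Y\to Y/G$ is a homogeneous space. The equivariant affine maps $X\to R$ over $Y_K$ form a $K$-vector space. Over $\overline K$ this becomes the space of stabilizer-equivariant affine maps on one fibre. Surjectivity is an open condition, so (b) gives an equivariant affine bundle $X\to R$.

By (a), the general stabilizer on the tower $R$ is $H_u$. Replacing $Y$ by $R$, and $K$ accordingly, we may assume that $R=0$ and $H$ is unipotent.

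In characteristic zero, a homogeneous space with unipotent geometric stabilizers is dominated by a torsor. This holds because every class in $H^2$ with unipotent kernel is neutral (Douai; see [Bor, §§4, 7]). Twist everything by this torsor, which does not change the invariant fields. Now $Y_K$ has a $K$-point $y$, whose stabilizer $H$ is a unipotent $K$-group.

By Miyata's lemma, $\mathbb C(X)^G=K(X_y)^H$ is purely transcendental over $K$. Its transcendence degree is at least $\varepsilon\ge\ell:=\ell(G)$. It therefore suffices to show that $K(t_1,\dots,t_\ell)$ is rational over $\mathbb C$.

Let $Z$ be the twist of $G/S$. Then $K(Z)=K(t_1,\dots,t_\ell)$ by Lemma 2.1. Since $H$ is unipotent, $K(Z)$ is purely transcendental over $K(Z)^H$ by Rosenlicht's theorem. Finally,
$$K(Z)^H=\mathbb C(Y\times G/S)^G=\mathbb C(Y)^S$$
is rational by Lemma 2.2. ∎

When $H$ is unipotent we take $R=0$. Otherwise $R$ will usually be a $G$-module, viewed as a trivial bundle.

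Suppose that $H_u$ acts by translations on an affine quotient $\Phi$ of $X_y$. The reductive group $H/H_u$ has a fixed point on $\Phi/H_u$, so $\Phi/H_u$ is an $H/H_u$-module. This gives the following test.

**Weight-one test.** Suppose moreover that $H/H_u\subset\mathbb G_m$ acts with weight one on both $\Phi/H_u$ and $R_y\ne0$. Then (a) and (b) hold provided $\dim\Phi-\dim H_u\ge\dim R_y$.

## 3. Some generic stabilizers

We use three standard facts without further comment.

* The stabilizer in $PGL_2$ of a general point of $\mathbb P(V_k)$ is finite for $k=3$, the Klein four-group for $k=4$, and trivial for $k\ge5$.
* The Wronskian of a general $j$-plane in $V_k$ is a general form of degree $j(k+1-j)$.
* Exact sequences $0\to\mathcal S\to\mathcal O^k\to\mathcal Q\to0$ of bundles on $\mathbb P^1$ with given ranks and degrees form an irreducible family. For the general one, $\mathcal S$ and $\mathcal Q$ are *balanced*: the degrees of their summands differ by at most one.

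**Lemma 3.1.** *The following actions are generically free:*

1. *$PGL_k\times PGL_2$ on $\mathbb P(S^2\mathbb C^k\otimes V_c)$, for $k=2,\ c\ge3$ and for $k=3,\ c\ge2$;*
2. *$PGL_2\times PGL_2$ on $\mathbb P(V_3\otimes V_c)$, for $c\ge3$;*
3. *$PGL_a\times PGL_2$ on $\operatorname{Gr}(k,\mathbb C^a\otimes V_m)$, for $m\ge3$ and $(a,k)=(2,6)$ or $(4,10)$.*

*Proof.* (1) Diagonal matrices show that the determinant is a general form of degree $kc\ge6$. So a stabilizing element lies in $PGL_k$. It fixes at least three general quadrics, and hence is trivial.

(2) A nontrivial element of $PGL_2$ has eigenspaces of codimension at least 2 on $V_c$ for $c\ge3$. So every fixed locus has codimension at least 8, while the group has dimension 6.

(3) A nontrivial element lifts to an operator $\gamma$ with $\operatorname{rank}(\gamma-\lambda)\ge3$ for all $\lambda$. Conjugates of multiples of $\gamma$ degenerate to a square-zero operator $\nu$ of rank 3. To see this, scale the companion blocks of $\gamma$ to Jordan blocks, and then use the closure order on nilpotent orbits.

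Put $c=a(m+1)-k$. The $\nu$-stable $k$-planes $\Pi$ with $\dim\nu\Pi=j$ form a family of dimension at most $j(3-j)+(k-j)(c-3+j)$. By semicontinuity, the fixed locus of $\gamma$ has codimension at least
$$\min(3k,\ c+2k-4,\ 2c+k-4,\ 3c).$$
In the two cases this is at least 6 and 18, while conjugacy classes have dimension at most 4 and 14. A nontrivial stabilizer contains a nontrivial element that is unipotent or of finite order. Such elements form countably many classes, so the general stabilizer is trivial. ∎

The next lemma describes a classical prehomogeneous space (cf. [SK]).

**Lemma 3.2.** *Let $\dim P=2$ and $\dim F=5$. The group $GL(P)\times GL(F)$ has an open orbit in $P\otimes\Lambda^2F$, whose complement has codimension at least 2. A point $\sigma$ of this orbit determines a plane $F_2\subset F$, a one-dimensional space $L$, and isomorphisms*
$$F_2=P^*\otimes L,\qquad F_3:=F/F_2=\operatorname{End}_0(P)\otimes L^{-1}.$$
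*The space $Q=\Lambda^2F/\sigma(P^*)$ has a filtration $\Lambda^2F_2\subset Q'\subset Q$. Here $Q/Q'=\Lambda^2F_3$, and $Q'/\Lambda^2F_2$ is $S^3P$ up to a character. The stabilizer of $\sigma$ is $\mathcal D\rtimes(GL(P)\times GL(L))$, where*
$$\mathcal D=\operatorname{Hom}(Q'/\Lambda^2F_2,\Lambda^2F_2)\subset\operatorname{Hom}(F_2\otimes F_3,\Lambda^2F_2)=\operatorname{Hom}(F_3,F_2).$$

*Proof.* By Kronecker's normal form, the kernels of the members of a general pencil span a three-dimensional space $F_2^\perp$, isotropic for the whole pencil. The off-diagonal block embeds $F_3^*$ as a nondegenerate hyperplane in $P\otimes F_2$. Let $L$ be the quotient. This gives the two isomorphisms, and $Q'=(F_2\wedge F)/\sigma(P^*)$.

An element of $\operatorname{Hom}(F_3,F_2)$ fixes $\sigma$ exactly when it kills $\sigma(P^*)$. This gives the stabilizer, of dimension 9, so the orbit is open. No nontrivial character is trivial on the stabilizer, so the complement contains no divisor. ∎

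## 4. The parameter space

Let $d=4$ or $5$, let $g\ge2d-1$, and put $n=g+d-1$. The general $d$-gonal curve has a unique $g^1_d$ [AC]. So $\mathcal M^1_{g,d}$ is birational to the space of degree $d$ covers of $\mathbb P^1$, taken up to isomorphisms of source and target.

By Casnati–Ekedahl and Casnati ([CE, Ca]; see also [CL, §3]), a cover is equivalent to two bundles $E,F$, an isomorphism $\iota$ of determinants, and a section $w\in W$ satisfying an open condition. Here $\deg E=n$, and the other data are as follows.

| $d$ | ranks of $E,F$ | $\iota$ | $\mathcal A$ | $\mathcal B$ | $W$ |
|---|---|---|---|---|---|
| 4 | 3, 2 | $\det F\cong\det E$ | $F^\vee$ | $E$ | $H^0(\mathcal A\otimes S^2\mathcal B)$ |
| 5 | 4, 5 | $\det F\cong(\det E)^2$ | $E\otimes\det E^{-1}$ | $F$ | $H^0(\mathcal A\otimes\Lambda^2\mathcal B)$ |

For a general cover, $E$ and $F$ are balanced ([Ma3, §3], [DP, §5]). For $d=5$ this follows from Bertini's theorem as in [Bo, §3], since $\mathcal A\otimes\Lambda^2\mathcal B$ is globally generated unless $g=10,15$. In those two genera the only restriction is that one entry of the skew matrix is a constant vector in a given subspace. The group $GL_4$ moves a nonzero entry in every direction, so the same transversality argument applies.

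Fix balanced $E,F$, and let $\Gamma=\operatorname{Aut}(\mathbb P^1,E,F,\iota)$. We must prove that **$W/\Gamma$ is rational.**

Write
$$\mathcal A=A_0\otimes\mathcal O(\alpha)\oplus A_1\otimes\mathcal O(\alpha+1),\qquad \mathcal B=B_0\otimes\mathcal O(\beta)\oplus B_1\otimes\mathcal O(\beta+1),$$
with $A_0,B_0\ne0$. Put $r=\dim A_1$, $s=\dim B_1$ and $m=\alpha+2\beta$. We write $A=A_0$ if $r=0$, and $B=B_0$ if $s=0$. The bundle defining $W$ has degree $2n$, so
$$n=6m+3r+4s\quad(d=4),\qquad n=20m+5r+8s\quad(d=5).$$

The group $\Gamma$ is the image of $(\operatorname{Aut}\mathcal A\times\operatorname{Aut}\mathcal B)\rtimes SL_2$ in $GL(W)$. Call an element *vertical* if it acts trivially on $\mathbb P^1$. Vertical elements are pairs $(a,b)$ modulo the scalars $(\lambda^{-2},\lambda)$. We write $a_i,b_i$ for the induced maps on $A_i,B_i$. When $b_0$ is a scalar, we normalize it to be 1.

The unipotent radicals $U_A,U_B$ of $\operatorname{Aut}\mathcal A$ and $\operatorname{Aut}\mathcal B$ have Lie algebras
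$$\mathfrak u_A=\operatorname{Hom}(A_0,A_1)\otimes V_1,\qquad\mathfrak u_B=\operatorname{Hom}(B_0,B_1)\otimes V_1.$$
These are $\Gamma$-modules. Decompose $W=W_0\oplus W_1\oplus W_2$ by degree in $B_1$. Then $W_2$ and $W_1\oplus W_2$ are submodules, and $U_B$ translates $w_1$ by $\mathfrak u_Bw_0$.

The definition of $\ell=\ell(\Gamma)$ gives the following bounds.

* For $d=4$: $\ell\le9$.
* For $d=5$ and $r=0$: $\ell\le23$, and $\ell\le19$ if $s=2,3$.
* For $d=5$ and $r$ odd: $\ell\le14$, and $\ell=10$ if $s=1$.

Unless stated otherwise, we apply Proposition 2.3 with $G=\Gamma$ and $X=W$.

## 5. Tetragonal curves with $(r,s)\ne(0,0)$

Put $c=2m+r$, so that $n=3c+4s$. The case $s=1$, $c=2$ is genus 7, which is [BBC].

### 5.1. The case $s=0$, $r=1$

Here $m\ge2$. Take $Y=A_0\otimes S^2B\otimes V_m$. By Lemma 3.1(1), $H=U_A\rtimes\mathbb G_m$, where $\mathbb G_m$ scales $A_1$. The weight-one test applies to $\Phi=X_y$ and $R=\mathfrak u_A$. We get $\varepsilon=6(m+2)-4\ge20$.

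### 5.2. The case $s=1$, $c\ge3$

Take $Y=W_0$. A general $w_0$ embeds $\mathcal A(2\beta)^\vee$ in $S^2B_0\otimes\mathcal O$. The quotient map onto $\mathcal O(c)$ is a general point of $\mathbb P(S^2B_0^*\otimes V_c)$. By Lemma 3.1(1), $H=U_B\rtimes\mathbb G_m$, where $\mathbb G_m$ scales $B_1$.

The weight-one test applies to $\Phi=W_1$, of dimension $2c+8$, and $R=\mathfrak u_B$, of dimension 4. Since $\dim W_2=c+6$, we get $\varepsilon=3c+6\ge15$.

### 5.3. The case $s=2$, $c\ge2$

Take $Y=W/W_2$. A general $w_0$ is a nowhere vanishing section of $\mathcal A(2\beta)$, with quotient $\mathcal O(c)$. The class of $w_1$ modulo $\mathfrak u_Bw_0$ is a general element of $B_1\otimes V_{c+1}$.

A vertical element of $H$ has $a=1$, because $a$ fixes $w_0$ and $m\ge1$. Then $b_1=1$, and finally $b=1$. Taking the Wronskian, we see that $H$ embeds in the stabilizer of a general form of degree $2c$.

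If $c\ge3$, then $H=1$ and $\varepsilon=3(c+6)$.

If $c=2$, then $H$ lies in a Klein group. Its nontrivial elements have trace zero on $W_2=A\otimes S^2B_1\otimes V_3$, because their lifts to $SL_2$ have trace zero on $V_3$. So $W_2$ is a sum of at least six regular representations of $H$. Take $R=V_2$, which gives $\varepsilon=21$.

### 5.4. The case $s=2$, $c=1$ (genus 8)

Let $x$ span $B_0$. The two components of $w$ are $\lambda_ix^2+xL_i+Q_i$ for $i=0,1$, with coefficients of degrees $i,i+1,i+2$. Let $Y$ be obtained by forgetting $Q_1$, so that $\dim X_y=12$.

A unique element of $U_A\times U_B$ makes $\lambda_1=L_0=0$. Then $H$ lies in the Levi subgroup and fixes general elements $Q_0\in S^2B_1\otimes V_2$ and $L_1\in B_1\otimes V_2$. The stabilizer of the general $3\times3$ matrix $[Q_0]$ in $PGL(B_1)\times PGL_2=SO_3\times SO_3$ is finite. It acts faithfully, hence generically freely, on $\mathbb P(B_1\otimes V_2)$.

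So $H$ consists of scalars with $a_0=b_0=1$ and $b_1^2=a_1b_1=1$. Thus $H=\mu_2$, acting by $-1$ on both $X_y$ and $R=\mathfrak u_A$. We get $\varepsilon=10$.

## 6. Pentagonal curves with $r=0$, $s\ne0$

Here $\mathcal A(2\beta)=A\otimes\mathcal O(m)$ with $\dim A=4$. Since $n\ge13$, we have $m\ge0$, and $m\ge1$ if $s=1$.

### 6.1. The case $s=1$

Take $Y=W_0$. A general $w_0$ embeds $\mathcal O(-m)^4$ in $\Lambda^2B_0\otimes\mathcal O$. Its orthogonal complement for the Plücker form is $\mathcal O(-2m)^2$, spanned by two general elements of $\Lambda^2B_0\otimes V_{2m}$.

Their Gram matrix is a general element of $S^2\mathbb C^2\otimes V_{4m}$. Indeed, $\Lambda^2B_0$ is a sum of three hyperbolic planes, and we can use one plane to prescribe each entry.

By Lemma 3.1(1), an element of $H$ is vertical and acts on this complement by a scalar. The fibres of the complement span $\Lambda^2B_0$, so $b_0$ is a scalar. Hence $H=U_B\rtimes\mathbb G_m$, where $\mathbb G_m$ scales $B_1$.

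Apply the weight-one test to $\Phi=W_1$, of dimension $16(m+2)$, and $R=\mathfrak u_B$, of dimension 8. We get $\varepsilon\ge32$.

### 6.2. The case $s=2$

A general $w_0$ gives a general exact sequence
$$0\to\Lambda^2B_0^*\otimes\mathcal O(-m)\to A\otimes\mathcal O\to\mathcal O(3m)\to0.$$
Let $\bar w_1$ be the image of $w_1$ under the resulting surjection $W_1\to B_0\otimes B_1\otimes V_{4m+1}$. Let $Y$ be the bundle of pairs $(w_0,\bar w_1)$. Then $\dim X_y=48+4m$, and $H$ contains the 12-dimensional group $U_B$.

If $m\ge2$, then $A\subset V_{3m}$ has a general Wronskian of degree at least 12, so $H$ is vertical. If $m=1$, then $w_0$ identifies $A$ with $V_3$ and $B_0$ with $V_2$, up to scalars. Multiplication sends $\bar w_1$ to a general pencil in $V_7$, so again $H$ is vertical. In both cases $a$ and $b_0$ are scalars, and after normalization $a=1$ and $b_1=1$. Thus $H=U_B$ and $\varepsilon\ge40$.

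If $m=0$, then $w_0$ identifies $\Lambda^2B_0^*$ with a hyperplane $A'\subset A$. The general $3\times2\times2$ tensor $\bar w_1$ identifies $B_1$ with $V_1$ and $B_0$ with $V_2$, up to scalars. So $Y$ has a dense orbit, and $H_u=U_B\times\operatorname{Hom}(A/A',A')$ has dimension 15. The group $H/H_u$ is an extension of $PGL_2$ by the $\mathbb G_m$ that scales $B_1$ and $A/A'$ inversely.

The space $\Phi=X_y/W_2$ is modelled on
$$A'\otimes B_0\otimes B_1\otimes V_1\cong V_2\otimes V_2\otimes V_1\otimes V_1.$$
On it, $H_u$ acts by translations and $\mathbb G_m$ has weight one. It contains $V_6$, whereas $\operatorname{Lie}H_u\cong(V_2\otimes V_1\otimes V_1)\oplus V_2$ does not. So $X_y$ surjects equivariantly onto $V_6$, on which $H/H_u$ acts generically freely. Take $R=\Gamma\times^HV_6$. Then $\varepsilon=48-15-7=26$.

### 6.3. The case $s=3$

Take $Y=W/W_2$. A general $w_0$ gives a balanced rank 3 quotient $\mathcal Q=(A\otimes\mathcal O)/\mathcal O(-m)$. The class of $w_1$ modulo $\mathfrak u_Bw_0$ is a general element of $B_0\otimes B_1\otimes H^0(\mathcal Q(m+1))$. On $\mathbb P^1\times\mathbb P(B_0^*)$, with first projection $p$, this is a map
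$$B_1^*\otimes\mathcal O(0,-1)\to p^*\mathcal Q(m+1).$$
Its determinant defines a curve $C$ of bidegree $(4m+3,3)$.

Every smooth $C$ of this bidegree occurs. To see this, choose a general line bundle $\mathcal L$ on $C$ with $p_*\mathcal L(0,-1)\cong\mathcal O^3$. Then $p_*\mathcal L$ is balanced of degree $4m+3$, so it is isomorphic to $\mathcal Q(m+1)$. The relative resolution of the diagonal presents $\mathcal L$ as the cokernel of a map as above.

By Lemma 3.1(2), an element of $H$ is vertical with $b_0=1$. It acts by a scalar on the cokernel, which is a line bundle on $C$. So $b_1$ is a scalar $\tau$, and $a$ fixes $w_0$ and acts on $\mathcal Q$ by $\tau^{-1}$. The $U_B$-component is determined by $a$.

If $m\ge1$, then $A$ injects into $H^0(\mathcal Q)$. Hence $H=1$ and $\varepsilon=12(m+3)$.

If $m=0$, then $H=\mathbb G_a^3\rtimes\mathbb G_m$. Apply the weight-one test to $\Phi=(A/w_0)\otimes\Lambda^2B_1\otimes V_2$, of dimension 27, and $R=\mathfrak u_B$, of dimension 12. We get $\varepsilon=36-3-12=21\ge19$.

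### 6.4. The case $s=4$

Here $W_0=0$. Take $Y=W/W_2$, the space of $4\times4$ matrices of forms of degree $m+1$, and take $R=\mathfrak u_B$. The determinant is a general form of degree $4(m+1)$.

If $m\ge1$, then $H$ is vertical and fixes at least three general matrices. So $H=U_B\rtimes\mathbb G_m$, with $b_1=\tau$ and $a=\tau^{-1}$. The weight-one test applies to $\Phi=X_y$.

If $m=0$, diagonalize the pencil of matrices. Then $H/U_B$ is an extension of the Klein group by the diagonal torus of $GL(B_1)$, which acts inversely on $A$. The Klein group permutes the four coordinate characters $\tau_i$ simply transitively. Each $\tau_i$ has multiplicity 2 in $\mathfrak u_B$ and multiplicity 9 in $W_2=A\otimes\Lambda^2B_1\otimes V_2$.

So $\mathfrak u_B$ is two copies of the module induced from $\tau_1$, and $X_y/U_B$ contains seven copies. This proves (b). Condition (a) holds because the torus acts generically freely on $\mathfrak u_B$, with quotient $(\mathbb P^1)^4$, and the Klein group permutes these four factors faithfully.

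In both cases $\varepsilon=24(m+3)-16\ge56$.

## 7. Pentagonal curves with $r\ne0$

Put $t=5m+2s$, so that $n=4t+5r$. The bundle $\Lambda^2\mathcal B(\alpha)$ has degree $2t$ and no $H^1$. It is globally generated unless $t=1$. Let $\sigma\in A_0\otimes H^0(\Lambda^2\mathcal B(\alpha))$ be the $A_0$-component of $w$.

### 7.1. The case $r=1$

Here $t\ge2$. Let $Y$ be the space of all $\sigma$. It has dimension $6t+30$.

First consider a single net $\sigma\in A_0\otimes\Lambda^2\mathbb C^5$. Its five Pfaffians lie in $S^2A_0$. The maximal minors of their coefficient matrix give $q\in S^2A_0^*$, of degree 10 in $\sigma$. Let $\Delta$ be the Chow form of $\operatorname{Gr}(2,5)$. It is irreducible of degree 15 in $\sigma$, and it vanishes exactly when the Pfaffians have a common zero.

If $\Delta\ne0$, then by [BE] the Pfaffians minimally generate a Gorenstein ideal with Hilbert function $(1,3,1)$, presented by $\sigma$. So $q$ is nondegenerate. The Pfaffians also determine $\sigma$ up to sign. Indeed, another skew presentation is $\sigma C=C^{\mathsf T}\sigma$, and $C^{\mathsf T}$ induces a degree zero endomorphism of the ideal, which must be a scalar.

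If $\Delta=0$, then $q$ is a multiple of evaluation at a common zero, so it has rank at most 1. Hence $q'=\operatorname{adj}(q)/\Delta$ is a polynomial covariant of degree 5. Since $\Delta$ cannot divide $q$, the locus $q=0$ has codimension at least 2.

Applied fibrewise, $q'$ gives an equivariant map
$$Y\dashrightarrow\mathbb P(S^2A_0\otimes V_t).$$
For general $\sigma\in Y$, the Pfaffians embed a twist of $\mathcal B$ as a subbundle of $S^2A_0\otimes\mathcal O$, and $q'$ determines this subbundle. So the general fibres of the map are orbits of the 25-dimensional group $\operatorname{Aut}\mathcal B$. The target has dimension $6t+5$, so the map is dominant.

By Lemma 3.1(1), an element of $H$ is vertical with $a_0$ scalar. The Pfaffian embedding shows that $b$ is scalar. So $H=U_A\rtimes\mathbb G_m$, where $\mathbb G_m$ scales $A_1$.

Apply the weight-one test to $\Phi=X_y$, of dimension $2t+20$, and $R=\mathfrak u_A$, of dimension 6. Then $\varepsilon=2t+8$, which is at least 14 for $t\ge3$. For $t=2$ we have $s=1$, and $\varepsilon=12\ge10$.

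### 7.2. The case $r=2$

Here $t\ge1$, and we change the group. Let $E_0,E_1$ be the two blocks of $E$, and let $\mathcal A_0,\mathcal A_1$ be the corresponding blocks of $\mathcal A$. Put $G=\operatorname{Aut}(\mathbb P^1,E_0,E_1)$, so that $\ell(G)=7$.

Consider triples $(F,\iota,\sigma)$ such that $\sigma\in H^0(\mathcal A_0\otimes\Lambda^2F)$ lies everywhere in the open orbit of Lemma 3.2. That lemma, with $P=\mathcal A_0$, gives bundles $F_2,F_3,L,Q',Q,\mathcal D$. Since $\det F=\det\mathcal A_0^{-1}\otimes L^{-1}$, the isomorphism $\iota$ identifies $L$ with $\det\mathcal A_0^{-1}\otimes(\det E)^{-2}$.

Computing degrees gives $\mathcal D\cong S^3\mathbb C^2\otimes\mathcal O(-t)$. The graded pieces of $\mathcal A_1\otimes Q$ are, in order,
$$\mathcal O(1-t)^2,\qquad\mathcal O(1)^8,\qquad\mathcal O(t+1)^6.$$
By the description of the stabilizer in Lemma 3.2, these triples have no automorphisms and are classified by
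$$\xi\in\Xi:=H^1(\mathcal D)\cong V_3\otimes V_{t-2}.$$

A general $w\in W$ gives such a triple. For $t\ge2$ this follows from global generation. For $t=1$ it follows by openness, since $\xi=0$ gives a balanced $F$.

The remaining component of $w$, modulo $U_A$, is an element of $H^0(\mathcal A_1\otimes Q)$. Let $X$ be the vector bundle with these fibres over the open subset of $\Xi$ where $F$ is balanced. It has rank $4t+32$, and $W/\Gamma$ is birational to $X/G$.

Scalars $(x_0,x_1)$ on $(E_0,E_1)$ act on $\mathfrak u_A$ by $u=x_1/x_0$, and on $\mathcal D$ by $\kappa=x_1^2/x_0^3$. These two characters are coordinates on the torus. The three graded pieces above have weights $u\kappa$, $u$ and $u/\kappa$.

*Suppose $t\ge5$.* Take $Y=\Xi$. By Lemma 3.1(2), $H$ consists of the vertical pairs $(x_0,g_1)$ with $x_0$ scalar and $\det g_1=x_0^3$. The map $(x_0,g_1)\mapsto g_1/x_0$ identifies $H$ with $GL_2$. The fibre $X_y$ is a sum of standard representations, and $R=\mathfrak u_A$ is a sum of four of them. We get $\varepsilon=4t+24$.

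*Suppose $t\le4$.* We claim that $H^1(\mathcal A_1\otimes Q')=0$ for general $\xi$. Indeed, $\xi$ is the class of the extension
$$0\to\mathcal O(1-t)\to Q'(\alpha+1)\to\mathcal O(1)^4\to0.$$
Its four components span $H^1(\mathcal O(-t))$, so the coboundary map is onto.

Hence $X$ is an affine bundle of rank $20-2t$ over
$$Y=\Xi\times H^0(\mathcal A_1\otimes\Lambda^2F_3).$$
A general point of the second factor embeds $\mathcal O(-t-1)^2$ in $S^2\mathbb C^2\otimes\mathcal O$, with general quotient $\mathcal O(2t+2)$. By Lemma 3.1(1), $H$ consists of scalars with $u=\kappa$.

If $t\ge2$, then also $\kappa=1$, so $H=1$ and $\varepsilon\ge12$. If $t=1$, then $H=\mathbb G_m$. Apply the weight-one test to $\Phi=H^0(\mathcal O(1)^8)$ and $R=\mathfrak u_A$. We get $\varepsilon=18-8=10\ge7$.

### 7.3. The case $r=3$

Here $t\ge0$. A general $\sigma$ has rank 4 at every point. For $t\ne1$ this follows from global generation. For $t=1$ it holds because the $\Lambda^2B_0$-component vanishes and the $B_0\otimes B_1$-component is a constant matrix of rank 2.

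So $\sigma$ determines an exact sequence $0\to\mathcal N\to\mathcal B\to\mathcal L\to0$, where $\mathcal N$ has rank 4 and carries a symplectic form with values in $\mathcal O(-\alpha)$. For general $\sigma$, the bundle $\mathcal N$ is balanced. Indeed, it is an orthogonal sum of rank 2 bundles, so it deforms to a balanced symplectic bundle. The extension deforms with it, and $\mathcal B$ is rigid.

Put $c=t+2$ and $\mathcal N'=\mathcal N\otimes\mathcal L(\alpha+1)$. This is a balanced symplectic bundle with values in $\mathcal O(c)$. We have
$$0\to\Lambda^2\mathcal N(\alpha+1)\to\Lambda^2\mathcal B(\alpha+1)\to\mathcal N'\to0,$$
and the first bundle has $h^0=12$ and $h^1=0$. Let $Y$ parametrize $\sigma$ together with the images in $H^0(\mathcal N')$ of the other three components of $w$. Then $\dim X_y=36$.

Three general sections span a subbundle $\mathcal O^3\subset\mathcal N'$. The form restricts to a nowhere vanishing skew form $\varphi\in\Lambda^2\mathbb C^3\otimes V_c$, with kernel $\mathcal O(-c)$.

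Conversely, fix such a $\varphi$. Symplectic rank 4 bundles containing $(\mathcal O^3,\varphi)$ exist locally and are locally isomorphic. Their automorphisms fixing $\mathcal O^3$ are the transvections $\mathcal Hom(\mathcal O(2c),\mathcal O(-c))$. So their isomorphism classes form an affine space under $H^1(\mathcal O(-3c))\cong V_{3c-2}$. The pairs consisting of $\varphi$ and such a class form an irreducible family, in which balancedness is open. Thus a general $y$ gives a general pair.

The stabilizer in $PGL_2$ of the net $\langle\varphi\rangle\subset V_c$ acts faithfully on this affine space. For $c\ge3$ it is finite, by the Wronskian, so $H$ is vertical. For $c=2$ it is $PGL_2$ acting on $V_4$, whose general stabilizer is the Klein group. In that case $\mathcal B\cong\mathcal N\oplus\mathcal L$, so the whole Klein group lifts to $H$.

A vertical element of $H$ has $a_1$ scalar, since the three components of $\varphi$ are independent. It then acts on $\mathcal N'$ by a scalar, since $H^0(\mathcal O(-3c))=0$. Normalize it so that $b|_{\mathcal N}=1$. Then $a_0=1$, $a_1=\tau$, and $b$ acts on $\mathcal L$ by $\tau^{-1}$. Therefore
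$$H_u=U_A\times\operatorname{Hom}(\mathcal L,\mathcal N),\qquad\dim H_u=6+\max(0,4-2t)\le10,$$
and $H_u$ acts on $X_y$ by translations. Take $R=\mathfrak u_A$, so that $\varepsilon\ge36-10-6=20$.

For $c\ge3$ the weight-one test applies. For $c=2$, the group $H/H_u$ is a central extension of the Klein group by $\mathbb G_m$. Lifts of the two generators anticommute, because $\mathfrak u_A$ is projectively $V_2\otimes V_1$. Such a group has a unique irreducible module of weight one, so (b) holds. Condition (a) holds because the Klein group acts faithfully on $\mathbb P(\mathfrak u_A)$.

## 8. The case $r=s=0$

Here $m\ge2$ if $d=4$, and $m\ge1$ if $d=5$. The integer $\beta$ is even, so $B=\operatorname{Hom}(\Theta^{\beta/2},\mathcal B)$ is a $\Gamma$-module. So is
$$M_j=H^0(\mathcal A\otimes\Theta^{(j-\alpha)/2})\cong A\otimes V_j\qquad(j\equiv m \bmod 2).$$
We have $W=N\otimes M_m$. Here $N=S^2B$ has dimension $k=6$ if $d=4$, and $N=\Lambda^2B$ has dimension $k=10$ if $d=5$.

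The group $GL(B)/\pm1$ acts generically freely on $N\otimes\mathbb C^4$. For $d=4$, four general conics have no common symmetry. For $d=5$, the five Pfaffians embed $B\otimes\det B^{-1}$ in $S^2\mathbb C^4$.

If $\dim M_m>k$, then $W$ is birational to the bundle $X=N\otimes\mathcal S$ over $Y=\operatorname{Gr}(k,M_m)$, where $\mathcal S$ is the tautological subbundle. We use this in 8.1 and 8.2.

### 8.1. The case $m\ge3$

By Lemma 3.1(3), $H$ is the kernel of $\Gamma\to PGL(A)\times PGL_2$. It acts on all the $M_j$ by the same character, and on $W$ as $GL(B)/\pm1$.

There is a rank 4 equivariant bundle $\mathcal S'$ on which $H$ acts by this character:

* for $d=4$, take $M_0^{\oplus2}$ or $M_1$, according to the parity of $m$;
* for $d=5$ and $m$ even, take $M_0$;
* for $d=5$ and $m$ odd, the first step of the proof of Proposition 2.3 gives an equivariant linear surjection $\mathcal S\to M_1$, and we take two copies of its rank 2 kernel.

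With $R=N\otimes\mathcal S'$ we get $\varepsilon=k(k-4)$. This is 12 for $d=4$ and 60 for $d=5$.

### 8.2. The case $d=5$, $m=2$ (genus 36)

We find the image $\overline H$ of $H$ in $PGL(A)\times PGL_2$ by two castling transformations [SK].

The annihilator of $\mathcal S_y$ is a general tensor in $\mathbb C^2\otimes A^*\otimes V_2$. It embeds $A$ as a general 4-plane in $\mathbb C^2\otimes V_2$. The annihilator of that 4-plane is a general $2\times2\times3$ tensor, which identifies $\mathbb P(V_2)$ with $\mathbb P(S^2\mathbb C^2)$. So $\overline H$ is the stabilizer of two general plane conics, a Klein group.

It lifts to the quaternion group acting on $\mathbb C^2$, whose centre acts by $-1$ on both $A$ and $\mathcal S_y$. Both are therefore sums of the two-dimensional irreducible module. Thus (b) holds for $R=N\otimes M_0$.

The Pfaffians of a general element of $N\otimes M_0$ define five general points of $\mathbb P(A^*)$. No nontrivial element of the fixed finite group $\overline H\subset PGL(A)$ preserves this set. The kernel of $H\to\overline H$ is $GL(B)/\pm1$, which acts generically freely. So (a) holds, and $\varepsilon=60$.

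### 8.3. The case $d=5$, $m=1$ (genus 16)

A general $w$ is a surjection $\Lambda^2B^*\to M_1$, whose kernel is a general pencil. Apply Lemma 3.2 to this pencil, with $F=B^*$. Then $W$ is birational to the bundle $X=\mathcal Hom(Q,M_1)$ over $\operatorname{Gr}(2,\Lambda^2B^*)$. Take $Y=\mathcal Hom(Q',M_1)$. Since $\dim X_y=24\ge23$, it suffices to show that $H=1$.

Let $y:Q'\to A\otimes V_1$ be general. The image of the line $\Lambda^2F_2$ determines a plane $A'\subset A$, and $y$ induces a general isomorphism $S^3P\to(A/A')\otimes V_1$. The determinant on the target pulls back to a general quadric on $S^3P$. This restricts to a general sextic on the twisted cubic. So an element of $H$ is scalar on $P$, hence scalar on $(A/A')\otimes V_1$, hence vertical.

Now $a\otimes1$ preserves the general 5-plane $y(Q')$. Its annihilator is a general pencil of $3\times4$ matrices, which has only scalar automorphisms. So $a$ is scalar, and $b$ acts on $Q'$ by a scalar. By Lemma 3.2, $b$ acts by the same scalar on $F_2$ and $F_3$, and its $\mathcal D$-component vanishes. Hence $H=1$.

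### 8.4. The case $d=4$, $m=2$ (genus 9)

Here a general $w$ is an isomorphism $S^2B^*\to A\otimes V_2$, so
$$W/\Gamma\sim(PGL(A)\times PGL_2)\backslash PGL_6/PGL(B).$$
The left-hand group preserves the natural symplectic form $\omega$ on $A\otimes V_2$ up to a scalar. So $W/\Gamma$ maps to
$$Y_0=PGSp_6\backslash PGL_6/PGL(B)\sim\mathbb P(\Lambda^2S^2B)/PGL(B).$$

Up to duality and a character, $\Lambda^2S^2B$ is the 15-dimensional module $H^0(T_{\mathbb P^2}(1))$. A general section has seven zeros, which determine it up to a scalar [CO]. By a dimension count these seven points are general. So $PGL(B)$ acts generically freely.

Over $\mathbb C(Y_0)$ we thus have a $PGL_3$-torsor and a $PGSp_6$-torsor that induce the same $PGL_6$-torsor. Let $\delta$ be the Brauer class of the first. The class of the second is $2\delta$, and it is 2-torsion. Since $3\delta=0$, both classes vanish, and both torsors are trivial.

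This has two consequences. First,
$$W/\Gamma\sim Y_0\times Z,\qquad Z=(PGL(A)\times PGL_2)\backslash PGSp_6,\qquad\dim Z=15.$$
Second, $Y_0\times\mathbb P^3$ is birational to the quotient of $\mathbb P^{14}$ by a Borel subgroup, which is rational by Lemma 2.2. It remains to prove that $Z$ is rational.

Put $G=GL(A)\times PGL_2=\operatorname{Aut}(\mathbb P^1,\mathcal O^2)$, so that $\ell(G)=4$. Then $Z=X/G$, where $X$ is the variety of bases $(e_i,f_i)$ of $A\otimes V_2$ satisfying
$$\omega(e_i,e_j)=\omega(f_i,f_j)=0,\qquad\omega(e_i,f_j)=\lambda\delta_{ij},\qquad0\ne\lambda\in\Lambda^2A.$$
Let $Y$ parametrize $(\lambda,e_1,e_2,e_3)$. Choosing these in turn shows that $Y$ is a tower, and $X\to Y$ is an affine bundle of rank 6.

The quadratic form on $V_2$ sends each $e_i$ to an element of $S^2A$. In general these three elements span $S^2A$, and the $V_2$-components of the $e_i$ span $V_2$. For example, take $e_i=p_i\otimes v_i$, with the $v_i$ orthonormal and the $p_i$ pairwise independent. So an element of $H$ acts by the same sign on $A$ and on $V_2$. That sign is $+1$, since $PGL_2=SO(V_2)$. Thus $H=1$ and $\varepsilon=6\ge4$, so $Z$ is rational.

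Sections 5–8 cover every triple $(m,r,s)$ with $g\ge2d-1$. This proves the Theorem. ∎
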